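# Sampling the sphere by orthogonal subspaces: a proof of the Klartag–Regev–Grupel conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset S^{n-1}$ have measure at least $e^{-c\sqrt n}$, and let $H$ be a random half-dimensional subspace. We prove that, except with probability $e^{-c\sqrt n}$, the geometric mean of the measures of $A\cap H$ and $A\cap H^\perp$ is at least $0.9$ times the measure of $A$. This settles a conjecture of Klartag and Regev in the stronger form due to Grupel. We obtain the sharp order of the error term, and extend the result to decompositions into several subspaces. As a consequence, the information complexity of the Vector-in-Subspace problem is $\Theta(\sqrt n)$. The previous lower bound was $\Omega(n^{1/3})$.

## 1. Introduction

Let $\sigma$ be the uniform probability measure on $S^{n-1}$. For a subspace $H$, let $\sigma_H$ be the uniform probability measure on its unit sphere and $P_H$ the orthogonal projection onto it. All sets, functions and protocols are Borel.

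### Previous results

Klartag and Regev [KR] proved that if $\sigma(A)\ge Ce^{-cn^{1/3}}$, then a random $H$ of dimension $n/2$ satisfies $\sigma_H(A)=(1\pm0.1)\sigma(A)$, except with probability $Ce^{-cn^{1/3}}$. Spherical caps show that the exponent $1/3$ is optimal. They proposed that a lower bound with exponent $1/2$ holds for the average of $\sigma_H(A)$ and $\sigma_{H^\perp}(A)$. Grupel strengthened this to the geometric mean.

**Conjecture** ([KR, §2], [Gr, Conjecture 1.1]). *There are $c,c',C>0$ such that if $\sigma(A)\ge e^{-c\sqrt n}$ and $H$ is uniform of dimension $\lfloor n/2\rfloor$, then*
$$\Pr\Big[\sqrt{\sigma_H(A)\,\sigma_{H^\perp}(A)}\ge0.9\,\sigma(A)\Big]\ge1-Ce^{-c'\sqrt n}.$$

Grupel proved it for sets that depend on only $c\sqrt n$ coordinates.

The conjecture arose from the Vector-in-Subspace problem $\mathrm{VSP}_n$. Alice holds a unit vector $x$, Bob holds $H$, and they must distinguish $x\in H$ from $x\in H^\perp$. One message of $O(\log n)$ qubits suffices. For classical protocols the following is known.

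- Raz [Ra] gave a protocol with $O(\sqrt n)$ bits, and [KR] proved that $\Omega(n^{1/3})$ bits are needed.
- Kerenidis, Laplante, Lerays, Roland and Xiao [KLLRX] extended the $\Omega(n^{1/3})$ bound to information complexity.
- Wang [Wa] recently proved that $\Omega(\sqrt n)$ bits of communication are needed. His proof bypasses the conjecture. It uses a cancellation over a complete rectangle partition, which need not hold on any single rectangle.

### New results

Fix $\varepsilon\in(0,1/3]$. Constants $c,C>0$ may depend on $\varepsilon$ and may change from line to line. We take $n\ge2$.

**Theorem 1.** *Let $\mathbb R^n=H_1\oplus\dots\oplus H_r$, $r\ge2$, be a uniformly random orthogonal decomposition with fixed dimensions $k_i\ge\varepsilon n$. Suppose $\log n\le d\le c\sqrt n$ and $\sigma(A)\ge e^{-d}$. Then, with probability at least $1-e^{-d}$,*
$$\prod_{i=1}^r\sigma_{H_i}(A)^{k_i/n}\ \ge\ \Big(1-\frac{Cd^2}{n}\Big)\sigma(A).$$
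*In particular, the conjecture is true.*

The order $d^2/n$ is optimal throughout this range (Section 8).

Theorem 1 comes from a structure theorem. Let $\mu$ be either the standard Gaussian measure on $\mathbb R^n$ or the uniform measure on $\sqrt n\,S^{n-1}$. Call $E$ a **$d$-cell**, with *beam* $\theta\in S^{n-1}$ and *level* $s\in[0,\sqrt d]$, if $\mu(E)\ge e^{-d}$ and
$$s\le\langle x,\theta\rangle\le\sqrt{s^2+4}\ \text{ on }E,\qquad \mu\big(\langle x,\varphi\rangle\ge t\mid E\big)\le2e^{-t^2/4}\tag{1}$$
for all $t\ge0$ and all unit $\varphi\perp\theta$. A subset of $S^{n-1}$ is a $d$-cell if its dilate by $\sqrt n$ is one. Every set splits into cells and a small remainder (Section 3). On a cell, the logarithm of the sampled measure is almost linear in $P_H$.

**Theorem 2.** *Let $\log n\le d\le c\sqrt n$, and let $E\subset S^{n-1}$ be a $d$-cell. There is a symmetric matrix $S_E$ of trace zero with the following property. If $\varepsilon n\le k\le(1-\varepsilon)n$ and $H$ is uniform of dimension $k$, then with probability at least $1-Ce^{-d}$,*
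$$\Big|\log\frac{\sigma_H(E)}{\sigma(E)}-\frac nk\operatorname{tr}(S_EP_H)\Big|\le\frac{Cd^2}{n}.$$

**Corollary 3.** *Let $n$ be large and even. Consider any randomized protocol, of any length, that solves $\mathrm{VSP}_n$ with error at most $1/3$. On independent uniform inputs $X,H$, its transcript $\Pi$ satisfies*
$$I(X;\Pi\mid H)+I(H;\Pi\mid X)\ge c\sqrt n.$$

As in [KLLRX], protocols halt on all inputs, and input distributions need not respect the promise. Together with Raz's protocol, Corollary 3 shows that the prior-free information complexity of $\mathrm{VSP}_n$ is $\Theta(\sqrt n)$. It also implies Wang's lower bound.

### Method and credit

Our method has a parallel in Santipach and Honig's analysis of random vector quantization for beamforming [SH]. They describe a channel by a single best beam, balance the gain of that beam against the exponent of a cap probability, and compute such exponents by a change of measure. Raz's protocol is a quantizer of this type.

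For an arbitrary set, we choose the beam with the best trade-off between gain and captured measure, and then remove it by a change of measure. Optimality of the beam forces every orthogonal direction to be sub-Gaussian. We use this twice: for the set $A$, and for the set of exceptional directions in Lemma 6.

The greedy removal of cells is analogous to the density-restoring partitions of [GPW]. The use of spherical harmonics and hypercontractivity follows [KR]. Wang [Wa] also decomposes measures into sub-Gaussian parts, by fixing many coordinates. His moment estimate replaces $d$ by $d+k^2$ in degree $k$. Our cells have a single distinguished direction, and our level inequality (Lemma 5) has no such loss. The realization of a random subspace as a top eigenspace in Lemma 7, with the accompanying use of Jensen's inequality, appears in [Wa].

## 2. Standard facts

Write $\gamma$ for standard Gaussian measure and $Z$ for a standard Gaussian vector. The symbols $\|\cdot\|_\gamma$ and $\|\cdot\|_\sigma$ denote $L^2$ norms. Let $\Pi_l$ be the projection onto the $l$-th Wiener chaos, and let
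$$U_\rho f(x)=\mathbb Ef\big(\rho x+\sqrt{1-\rho^2}Z\big)=\sum_l\rho^l\,\Pi_lf(x).$$
Hypercontractivity [Ja] gives $\|U_{\sqrt\lambda}f\|_\gamma\le\|f\|_{L^{1+\lambda}(\gamma)}$. It also gives $\|f\|_{L^d(\gamma)}\le d^{l/2}\|f\|_\gamma$ for $f$ in the $l$-th chaos and $d\ge2$. A polynomial of degree at most $j$ satisfies $\|\nabla^mp\|_\gamma\le j^{m/2}\|p\|_\gamma$. Tensors carry the Hilbert–Schmidt norm.

Let $\mathcal H_j$ be the space of harmonic homogeneous polynomials of degree $j$ on $\mathbb R^N$, $N\ge4$; see [Mü]. Each $p\in\mathcal H_j$ equals $T[x^{\otimes j}]$ for a symmetric traceless tensor $T$. It lies in the $j$-th chaos, and
$$\|p\|_\gamma^2=j!\,\|T\|^2=N(N+2)\cdots(N+2j-2)\,\|p\|_\sigma^2.\tag{2}$$

Fix a unit vector $u$ and write $x=tu+x'$ with $x'\perp u$. Every $p\in\mathcal H_j$ has a unique expansion
$$p=\sum_{a+l=j}G_{a,l}(t,|x'|^2)\,q_l(x'),\qquad q_l=q_l[p,u]\in\mathcal H_l(u^\perp),\tag{3}$$
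where
$$G_{a,l}(t,\rho)=\sum_{0\le i\le a/2}\frac{(-1)^i\,a!\;t^{a-2i}\rho^i}{(a-2i)!\,\prod_{m=1}^i2m(2m+2l+N-3)}.$$
Indeed, each summand in (3) is harmonic by direct differentiation, and the dimensions match. Functions of the form $F(t,|x'|)q_l(x')$ with different $l$ are orthogonal in $L^2(\gamma)$.

The product in the denominator is at least $2^ii!(N-1)^i$. Hence
$$|G_{a,l}(t,\rho)|\le\Big(|t|+\sqrt{a\rho/(N-1)}\Big)^a\qquad(\rho\ge0).\tag{4}$$
Since $\partial_t^aG_{a,l}=a!$, we also have
$$\sqrt{a!}\,\|q_l\|_\gamma\le\|G_{a,l}q_l\|_\gamma,\qquad a!\,\|q_l\|_\gamma\le\|\partial_u^ap\|_\gamma.\tag{5}$$
The first bound follows by pairing with $\mathrm{He}_a(t)q_l(x')$, where $\mathrm{He}_a$ is the monic Hermite polynomial. The second follows from orthogonality in $l$.

## 3. Splitting a set into cells

**Lemma 4.** *If $d\ge1$ and $\mu(A)\ge e^{-d}$, then $A$ contains an $8d$-cell.*

*Proof.* Both choices of $\mu$ satisfy the cap bound $\mu(\langle x,\theta\rangle\ge s)\le e^{-s^2/2}$. So the continuous function
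$$(\theta,s)\mapsto e^{s^2/4}\,\mu\big(A\cap\{\langle x,\theta\rangle\ge s\}\big),\qquad s\ge0,$$
is at most $e^{-s^2/4}$ and attains its maximum. Taking $s=0$ shows that the maximum is at least $\mu(A)/2\ge e^{-2d}$.

Let $(\theta,s)$ be a maximizer and put $A'=A\cap\{\langle x,\theta\rangle\ge s\}$. Then $s^2\le8d$ and $\mu(A')\ge e^{-4d}$.

Let $\varphi\perp\theta$ be a unit vector and $t>0$. A point of $A'$ with $\langle x,\varphi\rangle\ge t$ has component at least $\sqrt{s^2+t^2}$ in the direction of $s\theta+t\varphi$. Maximality therefore gives $\mu(\langle x,\varphi\rangle\ge t\mid A')\le e^{-t^2/4}$. It also gives $\mu(\langle x,\theta\rangle\ge\sqrt{s^2+4}\mid A')\le1/e$. Take $E=A'\cap\{\langle x,\theta\rangle\le\sqrt{s^2+4}\}$. ∎

**Proof of Theorem 1 from Theorem 2.** For small $c$, the hypothesis forces $n$ and $d$ to be large. Remove $16d$-cells from $A$ until the remainder has measure less than $e^{-2d}$. This produces at most $e^{16d}$ disjoint cells, of total measure at least $(1-e^{-d})\sigma(A)$.

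Each of them is also an $18d$-cell. Apply Theorem 2 with parameter $18d$ to every cell and every $H_i$. All the conclusions hold except with probability $Cre^{16d}e^{-18d}\le e^{-d}$. Since $\sum_i\operatorname{tr}(S_EP_{H_i})=\operatorname{tr}S_E=0$, Hölder's inequality gives
$$\prod_i\sigma_{H_i}(A)^{k_i/n}\ge\sum_E\prod_i\sigma_{H_i}(E)^{k_i/n}\ge e^{-Cd^2/n}(1-e^{-d})\sigma(A).$$
As $e^{-d}\le1/n$, this is the stated inequality.

For the conjecture, take $r=2$, $\varepsilon=1/3$, and $d$ a small multiple of $\sqrt n$. If $n$ is odd, the two exponents differ by $1/n$. This costs only a factor $e^{O(d/n)}$, because $\sigma_{H_i}(A)/\sigma(A)\le e^d$. Bounded $n$ is covered by the constant $C$ in the conjecture. ∎

## 4. A level inequality for sub-Gaussian functions

Let $K,d\ge1$. Call a function $b$ on $\mathbb R^N$, with values in a Euclidean space, **$(K,d)$-regular** if
$$|b|\le e^{Kd}\qquad\text{and}\qquad\int|b|\,e^{\langle x,\varphi\rangle^2/K}\,d\gamma\le K\quad\text{for all unit }\varphi.$$
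In Sections 4 and 5, constants depend only on $K$.

**Lemma 5.** *If $b$ is $(K,d)$-regular, $1\le j\le Kd$ and $0\le l\le j$, then*
$$\|\Pi_lb\|_\gamma\le C^j(d/j)^{l/4}.$$

Without the sub-Gaussian hypothesis, the usual level inequality gives only the exponent $l/2$.

*Proof.* Put $h_0=(1+|b|)/\int(1+|b|)\,d\gamma$, $h=U_{1/\sqrt2}h_0$ and $v=\nabla\log h$.

*Step 1: $v$ is bounded and sub-Gaussian.* Let $(X,X')$ have density $h_0((x+x')/\sqrt2)$ with respect to $\gamma\otimes\gamma$. Both marginals have density $h$. Gaussian integration by parts gives $v(X)=\mathbb E[X'\mid X]$.

Given $X$, the density of $X'$ with respect to $\gamma$ is at most $\sup h_0/\inf h_0\le e^{Cd}$. By Jensen's inequality, $e^{\langle y,v\rangle}\le e^{Cd+|y|^2/2}$ for all $y$, so $|v|^2\le Cd$.

Also, $X'$ has the law of $(Y+Z)/\sqrt2$, where $Y\sim h_0\gamma$ is independent of $Z$. Jensen's inequality and regularity give
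$$\mathbb Ee^{\langle y,v(X)\rangle}\le\mathbb Ee^{\langle y,X'\rangle}\le Ce^{C|y|^2}\qquad(y\in\mathbb R^N).\tag{6}$$

*Step 2: observe $v$ through Gaussian noise.* Fix $0<\lambda\le1/3$. Write $U=U_{\sqrt\lambda}$ and $m=U(hv)/Uh$. For $\omega\in\mathbb R^N$, set
$$h_\omega=h\,e^{\langle\omega,v\rangle-|v|^2/2},\qquad M(\omega)=\int h_\omega\,d\gamma.$$
Then $M$ is the density of $v(X)+Z$ with respect to $\gamma$, where $Z$ is independent of $X$. For fixed $x$, the function $\omega\mapsto Uh_\omega(x)/Uh(x)$ is a probability density with respect to $\gamma$, with mean $m(x)$. By Jensen, Cauchy–Schwarz and (6),
$$(Uh)^2e^{2\langle y,m\rangle}\le\Big(\int e^{\langle y,\omega\rangle}Uh_\omega\,d\gamma(\omega)\Big)^2\le Ce^{C_1|y|^2}\int\frac{(Uh_\omega)^2}{M(\omega)}\,d\gamma(\omega).$$
Choose $y=m(x)/C_1$ and integrate over $x$:
$$\int(Uh)^2e^{|m|^2/C_1}\,d\gamma\le C\int\frac{\|Uh_\omega\|_\gamma^2}{M(\omega)}\,d\gamma(\omega).\tag{7}$$

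Let $\vartheta=2\lambda/(1+\lambda)\le1/2$. Hypercontractivity and interpolation between $L^1$ and $L^2$ give
$$\|Uh_\omega\|_\gamma^2\le M(\omega)^{2-2\vartheta}\|h_\omega\|_\gamma^{2\vartheta}.$$
Since $\int M\,d\gamma=1$, Hölder's inequality bounds the right side of (7) by
$$C\Big(\int\|h_\omega\|_\gamma^2\,d\gamma(\omega)\Big)^{\vartheta}=C\Big(\int h^2e^{|v|^2}d\gamma\Big)^{\vartheta}\le Ce^{C\lambda d}.\tag{8}$$

*Step 3: a differential inequality.* Let $\Phi(\lambda)=\|U_{\sqrt\lambda}h\|_\gamma^2=\sum_l\lambda^l\|\Pi_lh\|_\gamma^2$. Then $\Phi\ge\Phi(0)=1$, and
$$\Phi'(\lambda)=\|U\nabla h\|_\gamma^2=\int(Uh)^2|m|^2\,d\gamma.$$
Apply Jensen's inequality with the probability measure $(Uh)^2d\gamma/\Phi$. By (7) and (8), this gives $\Phi'/\Phi\le C(1+\lambda d)$. Hence $\Phi(\lambda)\le Ce^{C\lambda^2d}$.

Finally, $|U_{\sqrt{\lambda/2}}\,b|\le(1+K)\,Uh$ pointwise. Therefore $(\lambda/2)^l\|\Pi_lb\|_\gamma^2\le Ce^{C\lambda^2d}$. Take $\lambda=\frac13\sqrt{j/(Kd)}$. ∎

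## 5. Harmonics along a random direction

**Lemma 6.** *Let $b$ be real-valued and $(K,d)$-regular, and suppose it vanishes for $|x|^2>2N$. Let $1\le j\le Kd$, and let $p$ be the $L^2(\gamma)$ projection of $b$ onto $\mathcal H_j$.*

*(i) For every unit $\varphi$ and $0\le r\le j$,*
$$\|\partial_\varphi^rp\|_\gamma\le C^jj^{r/2}(d/j)^{(j-r)/4}.$$

*(ii) If $u$ is uniform on $S^{N-1}$ and $a+l=j$, then*
$$\big(\mathbb E\,\|q_l[p,u]\|_\gamma^d\big)^{1/d}\le C^j(d/N)^{a/2}(d/j)^{l/4}.$$

*Proof.* (i) Expand $p$ along $\varphi$ as in (3), with summands $p_{(l)}=G_{a,l}q_l$. On $\varphi^\perp$, define
$$B(x')=\int b(t\varphi+x')\,G_{a,l}(t,|x'|^2)\,d\gamma(t).$$
By (4), on the support of $b$ we have
$$|G_{a,l}|\le(|t|+2\sqrt a)^a\le C^j\sqrt{a!}\,e^{t^2/(4K)}.$$
Together with Cauchy–Schwarz, this shows that $B/(C^j\sqrt{a!})$ is $(2K,d)$-regular. Lemma 5 and (5) give
$$\|p_{(l)}\|_\gamma^2=\langle b,p_{(l)}\rangle_\gamma=\langle B,q_l\rangle_\gamma\le C^j\sqrt{a!}\,(d/j)^{l/4}\|q_l\|_\gamma\le C^j(d/j)^{l/4}\|p_{(l)}\|_\gamma.$$
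The operator $\partial_\varphi^r$ kills $p_{(l)}$ when $l>j-r$, and has norm at most $j^{r/2}$ on $\mathcal H_j$. Sum over $l\le j-r$, using $d/j\ge1/K$.

(ii) The case $a=0$ follows from (i) and (5), so let $a\ge1$. Define $Q(x)=\partial_x^ap/a!$, where $\partial_x$ is the derivative along the vector $x$. This is a homogeneous polynomial of degree $a$ in $x$, with values in a finite-dimensional subspace of $L^2(\gamma)$. Write $|Q(x)|$ for its norm. By (5), $\|q_l[p,u]\|_\gamma\le|Q(u)|$.

Suppose that $t\ge d$, $L>0$ and $\gamma(|Q|\ge L)\ge e^{-t}$. By Lemma 4, the set $\{|Q|\ge L\}$ contains an $8t$-cell $E$, with some beam $\theta$ and level $s\le\sqrt{8t}$. Translating $\gamma(\cdot\mid E)$ by $-s\theta$ gives the probability density
$$h(x)=\gamma(E)^{-1}\,\mathbf 1_E(x+s\theta)\,e^{-s\langle x,\theta\rangle-s^2/2}$$
with respect to $\gamma$. On its support $0\le\langle x,\theta\rangle\le2$, so $h\le e^{8t}$. By (1), $h$ is $(K',t)$-regular for some $K'\ge K$ depending only on $K$.

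Let $\tilde h(x)=h(x)\,Q(s\theta+x)/|Q(s\theta+x)|$ on the support of $h$, and zero elsewhere. Then
$$L\le\int\langle\tilde h(x),Q(s\theta+x)\rangle\,d\gamma(x),\qquad Q(s\theta+x)=\sum_{r=0}^a\frac{s^r\,\partial_x^{a-r}\partial_\theta^rp}{r!\,(a-r)!}.$$
Since $p$ is harmonic, the tensor $\nabla^{a-r}\partial_\theta^rp$ is traceless. So $x\mapsto\partial_x^{a-r}\partial_\theta^rp$ lies in chaos $a-r$. By (2), its $L^2$ norm is at most $\sqrt{(a-r)!}\,j^{(a-r)/2}\|\partial_\theta^rp\|_\gamma$.

Now apply Lemma 5 to $\tilde h$, and part (i) to $p$:
$$L\le C^j\sum_{r=0}^a\Big(\frac tj\Big)^{(a-r)/4}\frac{t^{r/2}\,j^{a/2}}{r!\sqrt{(a-r)!}}\Big(\frac dj\Big)^{(j-r)/4}\le C^j\Big(\frac tj\Big)^{a/2}\Big(\frac dj\Big)^{l/4}.$$
The last step uses $1/m!\le e^jj^{-m}$ and $d\le t$.

Thus $|Q(Z)|$ is stochastically dominated by $C^j(d/j)^{l/4}((d+\mathcal E)/j)^{a/2}$, where $\mathcal E$ is a standard exponential variable. Since $\|d+\mathcal E\|_{L^{ad}}\le2jd$, we get
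$$\big\||Q(Z)|\big\|_{L^d}\le C^jd^{a/2}(d/j)^{l/4}.$$
Finally, $Q(Z)=|Z|^aQ(Z/|Z|)$. The two factors are independent, and $\||Z|^a\|_{L^d}\ge(\sqrt N/2)^a$. ∎

## 6. Averages over a random subspace

**Lemma 7.** *Let $m$ be large, and let $W\subset\mathbb R^m$ be uniform of dimension $k$, where $\varepsilon m/2\le k<m$. If $q\in\mathcal H_l(\mathbb R^m)$, $1\le l\le m$ and $d\ge2$, then*
$$\Big\|\int q\,d\sigma_W\Big\|_{L^d}\le(Cdl/m)^{l/4}\|q\|_\sigma.$$

*Proof.* The integral vanishes for odd $l$. Let $l=2r$ and $q=T[x^{\otimes2r}]$. Then
$$\int q\,d\sigma_W=\frac{(2r-1)!!}{k(k+2)\cdots(k+2r-2)}\,T[P_W^{\otimes r}].\tag{9}$$
Let $X=(\Gamma+\Gamma^\top)/2$, where $\Gamma$ is $m\times m$ with independent standard Gaussian entries. Realize $W$ as the span of the top $k$ eigenvectors of $X$. We claim that
$$\mathbb E\big[T[X^{\otimes r}]\mid W\big]=c_r\,T[P_W^{\otimes r}],\qquad c_r\ge(c\sqrt m)^r.\tag{10}$$

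Over $\mathbb C$, traceless symmetric tensors are spanned by the tensors $\zeta^{\otimes2r}$ with $\zeta^\top\zeta=0$. The polynomial $\zeta\mapsto\mathbb E[(\zeta^\top X\zeta)^r\mid W]$ is invariant under $O(W)\times O(W^\perp)$. It is therefore a homogeneous polynomial of degree $r$ in $\zeta^\top P_W\zeta$ and $\zeta^\top P_{W^\perp}\zeta$. When $\zeta^\top\zeta=0$, it equals $c_r(\zeta^\top P_W\zeta)^r$. By rotation invariance, $c_r$ does not depend on $W$.

Take $\zeta=x+\mathrm iy$ with unit vectors $x\in W$ and $y\in W^\perp$. This gives $c_r=\mathbb E[(x^\top Xx-y^\top Xy)^r\mid W]$. The difference is nonnegative, so $c_r\ge c_1^r$. If $\lambda_1\ge\dots\ge\lambda_m$ are the eigenvalues of $X$, then
$$c_1=\mathbb E\Big[\frac1k\sum_{i\le k}\lambda_i-\frac1{m-k}\sum_{i>k}\lambda_i\Big]\ge\mathbb E\,\frac1m\sum_i|\lambda_i-\lambda_k|\ge c\sqrt m,$$
by Wigner's semicircle law. This proves (10).

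The polynomial $T[X^{\otimes r}]=T[\Gamma^{\otimes r}]$ is harmonic in the entries of $\Gamma$, with $L^2$ norm $\sqrt{r!}\,\|T\|$. By (10), conditional Jensen and hypercontractivity,
$$\|T[P_W^{\otimes r}]\|_{L^d}\le(Cd/m)^{r/2}\sqrt{r!}\,\|T\|.$$
By (2), $\|T\|\le(3m)^r\|q\|_\sigma/\sqrt{(2r)!}$. Substitute these bounds in (9), and use $(2r-1)!!\sqrt{r!/(2r)!}\le r^{r/2}$. ∎

## 7. Proof of Theorem 2

Put $N=n-1$, $\kappa=d/\sqrt n$ and $f=\mathbf 1_E/\sigma(E)$. Let $\theta$ and $s$ be the beam and level of $E$. Write points of the sphere as
$$x=z\theta+\sqrt{1-z^2}\,y,\qquad y\in S^{N-1}\subset\theta^\perp.$$
Put $f_z(y)=f(x)$ and $\xi=\sqrt n\,z$, and let $\nu$ be the law of $z$ under $\sigma$. Only values of $z$ with $s\le\xi\le\sqrt{s^2+4}$ matter, and all suprema below are over this interval. Write $\mathbb E_E$ for the average over $E$.

**Step 1: the coordinate along the beam.** Define $\beta\in(0,\pi/2)$, a unit vector $u\perp\theta$, and $\tau$ by
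$$P_H\theta=\cos\beta\,(\cos\beta\;\theta+\sin\beta\;u),\qquad\cos^2\beta=\frac kn(1+\tau).$$
Let $W=H\cap\theta^\perp$. By rotation invariance, $(u,W)$ is independent of $\beta$, and $u$ is uniform on $S^{N-1}$. Given $u$, the subspace $W$ is uniform of dimension $k-1$ in $\{\theta,u\}^\perp$.

By concentration on the sphere, $|\tau|\le C\sqrt{d/n}$ except with probability $2e^{-d}$. Fix such a value of $\beta$. All probabilities and $L^d$ norms below refer to $(u,W)$.

Let $A_k=\Gamma(\frac k2)/(\sqrt\pi\,\Gamma(\frac{k-1}2))=\sqrt{k/2\pi}\,(1+O(1/k))$. Under $\sigma_H$, the density of $z$ with respect to $\nu$ is
$$w(z)=\frac{A_k\,(1-z^2/\cos^2\beta)^{(k-3)/2}}{A_n\cos\beta\,(1-z^2)^{(n-3)/2}}.$$
For $\xi^2\le d+4$ and $d=O(\sqrt n)$, Taylor expansion gives
$$\log w(z)=\frac\tau2(\xi^2-1)-\frac{n-k}{4kn}\,\xi^4+O\Big(d\tau^2+\frac{|\tau|d^2}{n}+\frac dn\Big).\tag{11}$$
In particular, $\log w=\frac\tau2(\xi^2-1)+O(\kappa^2)$.

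Given $z$, the law of $y$ under $\sigma_H$ is that of $\alpha u+\sqrt{1-\alpha^2}\,y'$ with $y'\sim\sigma_W$. Here
$$\alpha=\alpha(z)=\frac{z\tan\beta}{\sqrt{1-z^2}}=O\big(\sqrt{d/n}\big).$$
Define
$$R_\alpha g(u,W)=\int g\big(\alpha u+\sqrt{1-\alpha^2}\,y'\big)\,d\sigma_W(y'),\qquad\tilde w(z)=e^{\tau(\xi^2-\mathbb E_E\xi^2)/2}.$$
Since $\xi^2$ varies by at most $4$, we have $\tilde w=1+O(|\tau|)$ and $\mathbb E_E\tilde w=1+O(\tau^2)$. Since $f\ge0$, (11) gives
$$\frac{\sigma_H(E)}{\sigma(E)}=\exp\Big(\frac\tau2(\mathbb E_E\xi^2-1)+O(\kappa^2)\Big)\,J,\qquad J=\int\tilde w(z)\,R_{\alpha(z)}f_z\,d\nu(z).\tag{12}$$
Split $J=J_{\rm low}+J_{\rm high}$, according to whether the spherical harmonic degree in $f_z$ is at most $8d$ or larger.

**Step 2: high degrees.** The operator $R_\alpha$ is a contraction from $L^2(S^{N-1})$ to $L^2(u,W)$, and it commutes with rotations. By the Funk–Hecke formula, $R_\alpha^*R_\alpha$ acts on degree $j$ by the scalar
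$$\mathbb E\,P_j\big(\alpha^2+(1-\alpha^2)\langle y',y''\rangle\big).$$
Here $y',y''$ are independent and uniform on $S^{k-2}$, and $P_j$ is the Gegenbauer polynomial for $S^{N-1}$ with $P_j(1)=1$.

Laplace's formula [Mü] states that $P_j(t)=\mathbb E(t+\mathrm i\sqrt{1-t^2}\,\eta)^j$, where $\eta$ is a coordinate of a uniform point of $S^{N-2}$. The base always has modulus at most $1$. Except with probability $Ce^{-cn}$, both $\eta$ and the argument of $P_j$ have modulus at most $1/4$. The base then has modulus less than $1/e$. So the scalar is at most $e^{-j}+Ce^{-cn}$.

Since $\|f_z\|_\sigma\le e^d$, Minkowski's inequality gives $\|J_{\rm high}\|_{L^2}\le Ce^{-3d}$. Hence
$$|J_{\rm high}|\le e^{-d}\le\kappa^2\quad\text{except with probability }Ce^{-4d}.\tag{13}$$

**Step 3: a bound for each low-degree term.** For a bounded function $\psi(z)$, let $b_\psi=\int\psi(z)f_z\,d\nu(z)$. Let $b_{\psi,j}\in\mathcal H_j$ be its spherical harmonic component of degree $j$. For $a+l=j$, define
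$$Y_{a,l}[\psi]=\int q_l[b_{\psi,j},u]\,d\sigma_W.$$
This is linear in $\psi$, and it vanishes for odd $l$. We claim that, for $1\le j\le8d$,
$$\|Y_{a,l}[\psi]\|_{L^d}\le C^jd^{a/2}\kappa^{l/2}\sup|\psi|.\tag{14}$$

Assume $\sup|\psi|\le1$. Then $|b_\psi|\le b_1\le e^d$, and $b_1$ is the density of $y$ for a uniform point $x$ of $E$. For $\varphi\perp\theta$ we have $\sqrt N|\langle y,\varphi\rangle|\le2\sqrt n|\langle x,\varphi\rangle|$. So by (1), the function
$$\mathbb R^N\ni x\mapsto b_\psi(x/|x|)\,\mathbf 1_{\{|x|^2\le2N\}}$$
is $(K,d)$-regular for an absolute constant $K\ge8$. Its $L^2(\gamma)$ projection onto $\mathcal H_j$ is $b_{\psi,j}$ multiplied by
$$\frac{\mathbb E\big[|Z|^j\mathbf 1_{\{|Z|^2\le2N\}}\big]}{\mathbb E|Z|^{2j}}\ge C^{-j}N^{-j/2}.$$
By (2), $\|q_l\|_\sigma\le(N-1)^{-l/2}\|q_l\|_\gamma$. Lemma 6(ii) therefore gives
$$\big(\mathbb E_u\|q_l[b_{\psi,j},u]\|_\sigma^d\big)^{1/d}\le C^jd^{a/2}(d/j)^{l/4}.$$
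This is (14) when $l=0$. For $l\ge1$, apply Lemma 7 conditionally on $u$. It contributes a factor at most $(Cdj/n)^{l/4}$, which proves (14).

**Step 4: summation.** By (3),
$$J_{\rm low}=\sum_{a+l\le8d,\ l\text{ even}}Y_{a,l}[\psi_{a,l}],\qquad\psi_{a,l}=\tilde w\,G_{a,l}(\alpha,1-\alpha^2)\,(1-\alpha^2)^{l/2}.$$
The $(0,0)$ term is $\mathbb E_E\tilde w=1+O(\kappa^2)$. For the other terms, (4) gives $\sup|\psi_{a,l}|\le C^{a+l}(d/n)^{a/2}$. So by (14),
$$\|Y_{a,l}[\psi_{a,l}]\|_{L^d}\le(C\kappa)^{a+l/2}.$$
There are at most $r+1$ terms with $a+l/2=r$. For small $\kappa$, the terms with $a+l/2\ge2$ therefore have total $L^d$ norm at most $C\kappa^2$.

**Step 5: the two linear terms.** It remains to treat $(a,l)=(1,0)$ and $(0,2)$.

Let $\langle v_0,y\rangle$, with $v_0\perp\theta$, be the degree-one component of $b_\psi$ for $\psi(z)=z/\sqrt{1-z^2}$. Then
$$\frac nk\langle v_0,P_H\theta\rangle=(1+\tau)\tan\beta\,\langle v_0,u\rangle=Y_{1,0}[(1+\tau)\alpha].$$
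Also $\psi_{1,0}-(1+\tau)\alpha=(\tilde w-1-\tau)\alpha=O(d/n)$.

Let $y^\top S_0y$ be the degree-two component of $b_1$, where $S_0$ is symmetric and traceless with $S_0\theta=0$. In the expansion (3) of this polynomial,
$$q_0=u^\top S_0u=Y_{2,0}[1],\qquad q_2(x')=x'^\top S_0x'+\frac{q_0|x'|^2}{N-1}.$$
Since $\operatorname{tr}(S_0P_H)=\operatorname{tr}(S_0P_W)+q_0\sin^2\beta$, it follows that
$$\frac1k\operatorname{tr}(S_0P_H)=Y_{0,2}[1-1/k]+O(1/n)\,Y_{2,0}[1].$$
Also $\psi_{0,2}-(1-1/k)=O(\sqrt{d/n})$.

Put $\Lambda=\frac nk\langle v_0,P_H\theta\rangle+\frac1k\operatorname{tr}(S_0P_H)$. By (14), $\Lambda$ differs from the sum of the two linear terms by at most $Cd^{3/2}/n\le C\kappa^2$ in $L^d$. Together with Step 4, this gives
$$\|\Lambda\|_{L^d}\le C\kappa,\qquad\|J_{\rm low}-1-\Lambda\|_{L^d}\le C\kappa^2.$$

A random variable exceeds $e$ times its $L^d$ norm with probability at most $e^{-d}$. With (13), we conclude that $\log J=\Lambda+O(\kappa^2)$ except with probability $Ce^{-d}$.

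Finally, $\tau=\frac nk\operatorname{tr}\big((\theta\theta^\top-I/n)P_H\big)$. So (12) proves the theorem with
$$S_E=\frac{\mathbb E_E\xi^2-1}2\Big(\theta\theta^\top-\frac In\Big)+\frac{v_0\theta^\top+\theta v_0^\top}2+\frac{S_0}n.$$
This matrix is traceless, and it depends on neither $k$ nor $\beta$. ∎

## 8. Sharpness and information complexity

**Sharpness.** Let $n\to\infty$ through even values, with $k=n/2$ and $\log n\le d=O(\sqrt n)$. The set $A=\{x:d/2\le nx_1^2\le d/2+4\}$ has measure at least $e^{-d}$. Take $\theta$ to be the first coordinate vector.

With probability at least $1/2$ we have $|\tau|\le C/\sqrt n$. Replacing $H$ by $H^\perp$ replaces $\tau$ by $-\tau$. On this event, (11) gives
$$\sqrt{\sigma_H(A)\sigma_{H^\perp}(A)}=\exp\Big(-(1+o(1))\frac{d^2}{16n}\Big)\sigma(A).$$
So the error term in Theorem 1 has the right order, and the conjecture fails if its constant $c$ is taken large.

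**Proof of Corollary 3.** Let $\mu_0$ be the law of independent uniform $(X,H)$. Let $\mu_+$ and $\mu_-$ be the invariant laws with $X\in H$ and $X\in H^\perp$ respectively. Take $d=\kappa\sqrt n$ with $\kappa$ a small constant. For functions $f(x)$ and $g(H)$ with values in $[0,1]$, we claim that
$$\sqrt{\mu_+(fg)\,\mu_-(fg)}\ge(1-C\kappa^2)\,\mu_0(fg)-e^{-d}.\tag{15}$$
Put $A_t=\{f>t\}$. By Cauchy–Schwarz, the left side is at least
$$\int_0^1\mathbb E_H\Big[g(H)\sqrt{\sigma_H(A_t)\sigma_{H^\perp}(A_t)}\Big]dt.$$
The integrand is at least $(1-C\kappa^2)\sigma(A_t)\,\mathbb Eg-e^{-d}$. This is trivial if $\sigma(A_t)<e^{-d}$, and follows from Theorem 1 otherwise. This proves (15).

Include the public coins and the output in the transcript, and condition for now on the public coins. Let $p_0,p_+,p_-$ be the transcript distributions under $\mu_0,\mu_+,\mu_-$. By the rectangle property, whenever $p_0(\pi)>0$ we can write
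$$\Pr[\pi\mid x,H]=p_0(\pi)f_\pi(x)g_\pi(H),$$
where $f_\pi$ and $g_\pi$ are probability densities. With $D(f)=\int f\log f$, the information cost in the corollary is $\mathcal I=\mathbb E_{\mu_0}[D(f_\Pi)+D(g_\Pi)]$.

Every probability density satisfies $\int_{\{f>e^{d/3}\}}f\le3(D(f)+1)/d$. Apply (15) to $e^{-d/3}f_\pi\mathbf 1_{\{f_\pi\le e^{d/3}\}}$ and the same truncation of $g_\pi$. Summing over $\pi$ and averaging over the public coins gives
$$\mathbb E\sum_\pi\sqrt{p_+(\pi)p_-(\pi)}\ge1-C\kappa^2-\frac{3(\mathcal I+2)}d-e^{-d/3}.$$
By correctness, the transcript laws under $\mu_+$ and $\mu_-$ are at total variation distance at least $1/3$. So the left side is at most $\sqrt8/3$. For small $\kappa$ and large $n$, this forces $\mathcal I\ge c\sqrt n$. ∎
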